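\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand\BS{\mathcal B\Sigma}
\newcommand\lex{\leq_{\mathrm{lex}}}
\newcommand\pre{\preccurlyeq}
\newcommand\good{\mathit{good}}
\newcommand\pat{\mathit{path}}
\newcommand\nxt{\mathit{next}}

\title{The quantifier alternation hierarchy over trees is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A tree language is in $\Sigma_n$ if it is defined by a first-order sentence with $n$ blocks of quantifiers, the first one existential. We show that for every fixed $n\geq5$ it is undecidable whether a regular language of finite trees is in $\Sigma_n$. This holds for binary and for unranked trees, and for all the usual signatures that contain the ancestor relation. For unranked trees with the child relation, undecidability already holds for $\Sigma_4$, which is decidable over words. We also show that $\Sigma_2$ with the ancestor relation is decidable.
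\end{abstract}

\maketitle

\section{Introduction}

Which regular tree languages can be defined in first-order logic? Thomas asked for an algorithm answering this question~\cite{Tho84}; see~\cite{BDM26} for a recent account. His question started a program in which one takes a fragment of the logic and looks for a \emph{decidable characterization}: an algorithm that tells from a tree automaton whether its language is definable in the fragment. Benedikt and Segoufin gave one for first-order logic with the child relation~\cite{BeS09}, and Place and Segoufin gave one for the locally testable languages~\cite{PS11}.

We consider here the standard way of dividing first-order logic into fragments, the \emph{quantifier alternation hierarchy}. The level $\Sigma_n$ consists of the sentences with $n$ blocks of quantifiers, starting with an existential block. Its dual is $\Pi_n$ and its Boolean closure is $\BS_n$.

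Over words, deciding these levels is the dot-depth problem. Algorithms were found for $\Sigma_2$~\cite{PW97}, for $\BS_2$ and $\Sigma_3$~\cite{PZ19}, for $\Sigma_4$~\cite{Pla18} and for $\BS_3$~\cite{PZ24}. Decidability of every $\Sigma_n$ was claimed in the preprint~\cite{BCPS25}. The recent results go through \emph{separation}, which asks whether a language of the fragment contains one given regular language and avoids another. In particular, separation is decidable for $\Sigma_3$~\cite{Pla18}.

Over trees only the bottom of the hierarchy has been characterized. Boja\'nczyk, Segoufin and Straubing treated $\BS_1$~\cite{BSS12}, and Goubault-Larrecq and Schmitz solved separation by piecewise testable tree languages~\cite{GS16}. Boja\'nczyk and Segoufin treated $\Sigma_2\cap\Pi_2$~\cite{BoS10}.

We show that this sequence of results cannot be continued through the hierarchy. None of $\Sigma_n$, $\Pi_n$ and $\BS_n$ has a decidable characterization when $n\geq5$. For unranked trees with the child relation, separation is undecidable for $\Sigma_3$ and membership is undecidable for $\Sigma_4$. These are the two problems solved for words in~\cite{Pla18}. We also take one further step on the positive side: $\Sigma_2$ with the ancestor relation is decidable.

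The undecidability proof starts from a closure property. Among many copies of a subtree $s$, one can be replaced by a tree $s'$ without falsifying a given $\Sigma_n$ sentence, as long as $s$ has the $\Sigma_{n-1}$ properties of $s'$. We say that $s'$ is \emph{hidden} among the copies of $s$. In a tree, hidden subtrees can be nested to any depth, and a regular language can ask for one at every depth. The resulting chain of comparisons behaves like a queue that is subject to insertion errors. Definability then amounts to a bound on the length of this queue, and the existence of such a bound is undecidable.

\paragraph{\bf Other related work.}
Boja\'nczyk proved that separation by deterministic tree-walking automata is undecidable~\cite{Boj17}. Kuperberg proved that definability in positive first-order logic is undecidable for words over an ordered alphabet~\cite{Kup21}. Our flags play the role of his ordered letters, and they are the usual witnesses for the strictness of alternation hierarchies, as in~\cite{CH82}. To force a faulty machine to make one correct computation we use a shrinking space budget. This technique comes from~\cite{DFS98,May03,OW06}. The algorithm for $\Sigma_2$ combines a preservation theorem in the style of Sankaran, Adsul and Chakraborty~\cite{SAC14} with a theorem of Colcombet and L\"oding~\cite{CL10}.

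\paragraph{\bf Organization of the paper.}
Section~\ref{sec-notation} fixes the notation and states the results. Section~\ref{sec-necessary} gives the closure property. Section~\ref{sec-undec} contains the reduction, and Section~\ref{sec-child} gains one level for unranked trees with the child relation. Section~\ref{sec-two} treats $\Sigma_2$.

\section{Notations and preliminaries}\label{sec-notation}

\paragraph{\bf Trees.}
Trees are finite and nonempty, their nodes are labeled in a finite alphabet, and siblings are ordered. They are \emph{unranked} unless stated otherwise. A tree is \emph{binary} if every node has zero or two children. We write $x\leq y$ if $x$ is an ancestor of $y$, possibly equal to $y$, and $\lex$ for the lexicographic order on nodes. A \emph{subtree} consists of a node and all its descendants. A \emph{context} $C$ is a tree with a hole in place of one leaf, and $C[s]$ is the result of filling the hole with the tree $s$.

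\paragraph{\bf Logic.}
A language is \emph{regular} if it is definable in monadic second-order logic (MSO) from $\leq$, $\lex$ and the labels. A \emph{shape predicate} is a relation on nodes that is MSO-definable from $\leq$ and $\lex$ without using labels. Examples are child, left child, next sibling, leaf and closest common ancestor. A \emph{signature} $\sigma$ is a set of shape predicates that contains $\leq$. Formulas may always use equality and the labels.

A formula is in $\Sigma_n(\sigma)$ if it is equivalent to a prenex first-order formula over $\sigma$ with $n$ alternating blocks of quantifiers, the first one existential. Blocks may be empty. The negations of these formulas form $\Pi_n(\sigma)$ and their Boolean combinations form $\BS_n(\sigma)$. We use the same names for the corresponding classes of languages, and we omit $\sigma$ when it is $\{\leq\}$. All these classes are closed under conjunction and disjunction, and $\BS_n(\sigma)\subseteq\Sigma_{n+1}(\sigma)\cap\Pi_{n+1}(\sigma)$.

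\paragraph{\bf The problem.}
\emph{Membership} for a class asks whether a given regular language belongs to it. \emph{Separation} asks, given regular languages $L$ and $L'$, whether some language of the class contains $L$ and is disjoint from $L'$. The alphabet is part of the input. When we work over binary trees, sentences are evaluated on binary trees only.

\begin{thm}\label{thm-main}
Let $\sigma$ be any signature. Over binary trees and over unranked trees, for each of $\Sigma_n(\sigma)$, $\Pi_n(\sigma)$ and $\BS_n(\sigma)$, separation is undecidable if $n\geq4$ and membership is undecidable if $n\geq5$.
\end{thm}

\begin{thm}\label{thm-child}
Let $\sigma$ contain the child relation. Over unranked trees, for each of $\Sigma_n(\sigma)$, $\Pi_n(\sigma)$ and $\BS_n(\sigma)$, separation is undecidable if $n\geq3$ and membership is undecidable if $n\geq4$.
\end{thm}

The languages in our reductions are first-order definable from $\leq$ alone. Both theorems therefore also hold for unordered trees, with any signature that does not depend on the order of siblings.

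\begin{thm}\label{thm-two}
Separation and membership are decidable for $\Sigma_2(\sigma)$ and $\Pi_2(\sigma)$ over unordered trees with $\sigma=\{\leq\}$, and over ordered trees with $\sigma=\{\leq,\lex\}$. The trees may be binary or unranked, and the input languages are given by MSO sentences over $\sigma$.
\end{thm}

The proof of Theorem~\ref{thm-main} builds two languages from a Turing machine. If the machine uses bounded space, we write a separating sentence that uses only $\leq$. Otherwise we show that a necessary condition for separation fails, whatever the signature. We begin with this condition.

\section{Necessary conditions}\label{sec-necessary}

\paragraph{\bf The preorders.}
We use the Ehrenfeucht--Fra\"iss\'e preorders for $\Sigma_n$, in a version that accounts for all shape predicates at once. Fix an alphabet and a number $k$. Let $\bar x$ and $\bar x'$ be tuples of nodes of the same length in trees $t$ and $t'$.
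\begin{itemize}
\item $(t,\bar x)\pre_{0,k}(t',\bar x')$ if corresponding nodes of $\bar x$ and $\bar x'$ have the same label, and the two tuples satisfy the same label-free MSO formulas of quantifier rank at most $k$ over $\leq$ and $\lex$.
\item $(t,\bar x)\pre_{n+1,k}(t',\bar x')$ if for every tuple $\bar y$ of at most $k$ nodes of $t$ there is a tuple $\bar y'$ in $t'$ such that $(t',\bar x'\bar y')\pre_{n,k}(t,\bar x\bar y)$.
\end{itemize}
We write $t\pre_{n,k}t'$ when the tuples are empty.

\begin{lem}\label{lem-basic}
The following hold for all $n$ and $k$.
\begin{enumerate}
\item The relation $\pre_{n,k}$ is a preorder. It has finitely many equivalence classes for each length of tuples, and it contains $\pre_{n+1,k}$.
\item If $s\pre_{n,k}s'$ and $\bar x$ is a tuple of nodes of a context $C$, then $(C[s],\bar x)\pre_{n,k}(C[s'],\bar x)$.
\item Let $\varphi\in\Sigma_n(\sigma)$ and let $k$ be large enough for $\varphi$. If $t\models\varphi(\bar x)$ and $(t,\bar x)\pre_{n,k}(t',\bar x')$, then $t'\models\varphi(\bar x')$.
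\end{enumerate}
\end{lem}

\begin{proof}
Each item is proved by induction on $n$.

(1) Reflexivity and transitivity are immediate. The $\pre_{n+1,k}$-class of $(t,\bar x)$ is determined by the set of $\pre_{n,k}$-classes of its extensions $(t,\bar x\bar y)$, which gives finiteness. For the inclusion with $n=0$, take $\bar y$ empty and use the symmetry of $\pre_{0,k}$. The inclusion then passes from $n$ to $n+1$ by definition.

(2) We prove more generally that $(s,\bar y)\pre_{n,k}(s',\bar y')$ implies $(C[s],\bar x\bar y)\pre_{n,k}(C[s'],\bar x\bar y')$. For $n=0$ this is the usual composition property of MSO. It applies because a node of $C$ is related by $\leq$ and $\lex$ in the same way to all nodes placed in the hole. In the induction step, answer the new nodes in $C$ by themselves and the new nodes in $s$ by the hypothesis.

(3) For $n=0$, take $k$ at least the quantifier rank of the definitions of the shape predicates in $\varphi$. Otherwise write $\varphi=\exists\bar y\,\neg\psi$ with $\psi\in\Sigma_{n-1}(\sigma)$. Choose a witness $\bar y$ in $t$ and an answer $\bar y'$ in $t'$. If $\psi$ held in $(t',\bar x'\bar y')$, it would hold in $(t,\bar x\bar y)$ by induction. So $\bar y'$ is a witness in $t'$.
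\end{proof}

Hence no language of $\Sigma_n(\sigma)$ contains $L$ and avoids $L'$ if, for every $k$, there are $t\in L$ and $t'\in L'$ with $t\pre_{n,k}t'$. We produce such pairs with the next lemma. It is a counterpart for trees of the inequalities of Pin and Weil for the polynomial closure~\cite{PW97}.

\begin{lem}[Hiding]\label{lem-hide}
Let $n\geq1$ and $k$ be given. The following holds for every large enough $N$. Suppose that a tree $t$ has pairwise disjoint subtrees $s_1,\dots,s_N$, and that $s'_i\pre_{n-1,k}s_i$ for every $i$. Then for some $i$, the tree $t'$ obtained by replacing $s_i$ with $s'_i$ satisfies $t\pre_{n,k}t'$.
\end{lem}

\begin{proof}
Let $c$ be the number of $\pre_{n-1,k}$-classes of trees with a tuple of length at most $k$, and let $N>ck$. Choose one tuple of $t$ in each class that occurs in $t$. Some $s_i$ contains no node of a chosen tuple. Replace it with $s'_i$.

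Let $\bar y$ be a tuple of at most $k$ nodes of $t$ and let $\bar x$ be the chosen tuple of its class. Lemma~\ref{lem-basic}(2) gives $(t',\bar x)\pre_{n-1,k}(t,\bar x)\pre_{n-1,k}(t,\bar y)$. So $\bar x$ is an answer to $\bar y$.
\end{proof}

\section{Undecidability}\label{sec-undec}

\paragraph{\bf Members.}
To simulate large arities in binary trees we use a neutral label $\circ$. A node $y$ is a \emph{member} of $x$ if $x<y$, the label of $y$ is not $\circ$, and all nodes strictly between $x$ and $y$ have label $\circ$. This is a $\Pi_1$ condition, and so is being the root.

For a formula $\varphi$ with one free variable, $\Diamond\varphi$ holds at $x$ if some member of $x$ satisfies $\varphi$. We set $\Box\varphi=\neg\Diamond\neg\varphi$. For a language $P$, let $\Diamond P$ be the set of trees whose root has a member with its subtree in $P$, and define $\Box P$ dually. Restricting quantifiers to a subtree does not change the level of a formula. So, for formulas and for languages,
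\begin{equation}\label{eq-closure}
\text{$\Sigma_j$ is closed under $\Diamond$ and $\Pi_j$ is closed under $\Box$, for all $j\geq2$.}
\end{equation}

Let $t_1,\dots,t_r$ be trees whose roots are not labeled $\circ$. We write $a[t_1,\dots,t_r]$ for a tree with root label $a$ whose root has exactly the roots of $t_1,\dots,t_r$ as members. It is built from a binary tree with $r$ holes, fixed once for each $r$, in which all nodes other than the root have label $\circ$. It is binary if the $t_i$ are. In such a list, $t^N$ stands for $N$ copies of $t$.

\paragraph{\bf The reduction.}
We use deterministic Turing machines with a one-way infinite tape and a total transition function, started on the blank tape. A left move on the first cell leaves the head in place. A machine is \emph{bounded} if it visits finitely many cells. The halting problem reduces to boundedness: simulate the given machine, use a new cell at each step, and stay in place forever if it halts.

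\begin{prop}\label{prop-main}
Let $m\geq2$. From a machine $M$ one can compute $\Pi_{m+3}$ sentences defining languages $L$ and $L'$ such that:
\begin{enumerate}
\item if $M$ is bounded, some language $S\in\Pi_{m+2}$ contains $L'$ and is disjoint from $L$;
\item if $M$ is not bounded, then for every $k$ there are binary trees $T\in L\setminus L'$ and $T'\in L'$ with $T\pre_{m+2,k}T'$.
\end{enumerate}
\end{prop}

The alphabet will contain a label $b\neq\circ$, and the roots of $T$ and $T'$ will not be labeled $\circ$.

\begin{proof}[Proof of Theorem~\ref{thm-main} using Proposition~\ref{prop-main}]
Let $n=m+2$ and define
\[
K=\Box L'\ \cup\ \Diamond\bigl(\overline{L\cup L'}\bigr),
\]
where the bar denotes complement. We show that each of the following statements holds if and only if $M$ is bounded:
\begin{enumerate}
\item[(a)] $L$ is separable from $L'$ in $\Sigma_n(\sigma)$;
\item[(b)] $\Box L'$ is separable from $\Diamond L$ in $\BS_n(\sigma)$;
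\item[(c)] $K\in\Sigma_{n+1}(\sigma)$;
\item[(d)] $\Diamond K\in\BS_{n+1}(\sigma)$.
\end{enumerate}
The results for the classes $\Pi_n(\sigma)$ then follow by complementation.

Suppose that $M$ is bounded. The complement of $S$ is a separator for (a), and $\Box S$ is a separator for (b). A tree of $L\cup L'$ belongs to $S$ exactly when it belongs to $L'$. Hence
\[
K=\Box S\ \cup\ \Diamond\bigl(\overline{L\cup L'}\bigr).
\]
By \eqref{eq-closure} the first term is in $\Pi_n$ and the second is in $\Sigma_{n+1}$. So $K$ and $\Diamond K$ are in $\Sigma_{n+1}$.

Suppose that $M$ is not bounded. The trees $T$ and $T'$ refute (a). Fix $k$ and take $N$ large. Let $u=b[(T')^N]$. By Lemma~\ref{lem-hide}, replacing a suitable copy of $T'$ with $T$ gives a tree $u'$ with $u\pre_{n+1,k}u'$. We have $u\in\Box L'\subseteq K$, whereas $u'\in\Diamond L$ and $u'\notin K$. This refutes (c). It also refutes (b), because $\BS_n(\sigma)\subseteq\Sigma_{n+1}(\sigma)$.

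Finally let $v=b[(u')^N]$. Replacing a suitable copy of $u'$ with $u$ gives $v'$ with $v\pre_{n+2,k}v'$. Here $v\notin\Diamond K$ and $v'\in\Diamond K$. So the complement of $\Diamond K$ is not in $\Sigma_{n+2}(\sigma)$, which refutes (d).

The sentences used in the first case are correct on all trees, and the trees used in the second case are binary. The proof thus covers both settings.
\end{proof}

The rest of this section proves Proposition~\ref{prop-main}.

\subsection{Pointer systems}

We first reduce boundedness to a problem about words. A \emph{pointer system} consists of a finite alphabet $\Gamma$, two disjoint subsets $I,E\subseteq\Gamma$, and two relations $H\subseteq\Gamma\times\Gamma$ and $V\subseteq\Gamma\times(\Gamma\setminus I)$. A \emph{run} is a nonempty word $a_1\cdots a_\ell$, together with a nondecreasing map $\pi$ on $\{1,\dots,\ell-1\}$, such that $a_\ell\in E$ and, for every $i<\ell$,
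\[
a_i\notin E,\qquad (a_i,a_{i+1})\in H,\qquad i<\pi(i)\leq\ell,\qquad (a_i,a_{\pi(i)})\in V.
\]
The \emph{width} of the run is the largest value of $\pi(i)-i$, or $0$ if $\ell=1$. One may think of a queue, in which the message sent at time $i$ is received at time $\pi(i)$. Positions outside the range of $\pi$ are insertion errors.

\begin{lem}\label{lem-pointer}
From $M$ one can compute a pointer system such that:
\begin{enumerate}
\item if $M$ is bounded, the widths of the runs are bounded;
\item if $M$ is not bounded, then for every $N$ some run starts with $N$ letters of $I$.
\end{enumerate}
\end{lem}

\begin{proof}
We write a configuration on $h\geq1$ cells as a word of length $h$. Its $j$-th letter gives the content of cell $j$, the parity of $j$, and the state if the head is on that cell. Adjacent letters are therefore distinct. Let $c_h$ be the initial configuration on $h$ cells, and let $c_0$ be the empty word.

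A configuration is \emph{full} if the head is on its last cell. If $c$ has $h$ cells and is not full, let $\nxt(c)$ be the next configuration on $h$ cells. If it is full, let $\nxt(c)=c_{h-1}\#$, where $\#$ is a new symbol.

The \emph{block} of $c$ is the word of length $h+1$ with two tracks, whose \emph{input} track is $c\#$ and whose \emph{output} track is $\nxt(c)\#$. A \emph{history} is a concatenation of at least two arbitrary blocks in which the last block, and no other, has one cell. We tag the letters of the first block, and with another tag the last letter of the history.

Histories form a regular language. Take a finite automaton for it in which every state lies on an accepting path, and let $\Gamma$ be its set of transitions. Let $H$ relate consecutive transitions. Let $I$ be the set of transitions that read a letter of the first block and $E$ the set of those that read the last letter. Put $(a,a')\in V$ if $a'\notin I$ and the output of $a$ is the input of $a'$. Every run then spells a suffix of a history.

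Suppose that $M$ is not bounded. Start from $c_h$ with $h\geq\max(N,2)$ and iterate $\nxt$, erasing the final $\#$ whenever it appears. For each tape length the computation reaches a full configuration, so we eventually reach $c_1$. The blocks of these configurations form a history. Let the $j$-th position of each block point to the $j$-th position of the next block, or to the last position of that block if it is too short. Let the first position of the last block point to its second position. This gives the run required in~(2).

Suppose now that the head of $M$ stays within the first $s\geq1$ cells, and consider any run. Let $e_1<\dots<e_r=\ell$ be its positions with input $\#$. For $2\leq j\leq r$, let $d_j$ be the configuration of the block that ends at $e_j$.

We first show that $\pi(e_j)=e_{j+1}$, by downward induction on $j<r$. The position $\pi(e_j)$ is one of $e_{j+1},\dots,e_r$, which settles $j=r-1$. If $j<r-1$, then $d_{j+1}$ has at least two cells, so the output at $e_j+1$ is not $\#$. Hence
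\[
\pi(e_j)\leq\pi(e_j+1)<\pi(e_{j+1})=e_{j+2},
\]
and $\pi(e_j)=e_{j+1}$.

Adjacent positions with distinct outputs have distinct pointers. It follows that for $2\leq j<r$ the word $\nxt(d_j)$, with $\#$ erased, is a scattered subword of $d_{j+1}$.

We claim that every $d_j$ has at most $s+1$ cells. Otherwise take the last $j$ for which this fails. Then $j<r$ and $d_{j+1}$ is shorter than $d_j$. By the subword property, $d_j$ is full, it has $s+2$ cells, and $d_{j+1}=c_{s+1}$. The computation of $M$ on $s+1$ cells never becomes full, and all later blocks have at most $s+1$ cells. So the subword property forces $d_{j+1},\dots,d_r$ to follow this computation exactly. This is impossible, since $d_r$ has one cell.

Therefore $\pi(e_j)-e_j\leq s+2$ for all $j<r$. A block has at most one pair of adjacent equal outputs. So every position $i$ of the block ending at $e_j$ satisfies $\pi(i)-i\leq\pi(e_j)-e_j+1$. In the last block $\pi(i)-i=1$. The width is at most $s+3$.
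\end{proof}

\subsection{The two languages}

Fix the pointer system of Lemma~\ref{lem-pointer}. The tree alphabet consists of $\Gamma$ and the new labels $\circ,b,0,1,f_1,f_2,f_3$. A \emph{$\Gamma$-node} is a node with label in $\Gamma$. Its members with label $b$ are its \emph{bags}. Inside a formula, a label stands for the test for that label.

Let $\varphi_1$ say that some descendant has label $0$, and let $\varphi_{j+1}=\Diamond\neg\varphi_j$. Then $\varphi_j\in\Sigma_j$. Each $\Gamma$-node has three \emph{flags}:
\[
\mathit{marked}=\Diamond(f_1\wedge\Diamond\varphi_m),\quad
\mathit{idle}=\Diamond(f_2\wedge\Diamond\varphi_m),\quad
\mathit{intact}=\Diamond(f_3\wedge\Diamond\varphi_{m+1}).
\]
The first two are in $\Sigma_m$ and the third is in $\Sigma_{m+1}$. A $\Gamma$-node is \emph{active} if it is not idle.

The intended use of the flags is as follows. Active nodes stand for the positions of a run. The pointer $\pi(i)$ is stored in idle copies of the rest of the run, which are marked from position $\pi(i)$ on. The third flag forces the run to start with many letters of $I$.

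For $a\in\Gamma$, let $\good_a(x)$ say: if $y>x$ is a marked $\Gamma$-node and no marked $\Gamma$-node lies strictly between $x$ and $y$, then the label $a'$ of $y$ satisfies $(a,a')\in V$. This is a universal quantifier followed by a $\BS_m$ formula, so $\good_a\in\Pi_{m+1}$.

The language $L$ is defined by three conditions.
\begin{itemize}
\item[(A1)] The root is an active $\Gamma$-node.
\item[(A2)] Every $\Gamma$-node is intact, and every node with label in $E$ is marked.
\item[(A3)] If an active $\Gamma$-node has label $a\notin E$, then each of its bags has a member that is an active $\Gamma$-node with a label $a'$ such that $(a,a')\in H$.
\end{itemize}
The language $L'$ is defined by two conditions.
\begin{itemize}
\item[(B1)] Every active $\Gamma$-node with label $a\notin E$ has a bag that satisfies $\good_a$.
\item[(B2)] Every $\Gamma$-node with label outside $I$ has a strict ancestor that is a $\Gamma$-node and is not intact.
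\end{itemize}
Conditions (A1)--(A3) are in $\Pi_{m+2}$. Conditions (B1) and (B2) have the form $\forall x\exists y\,\psi$ with $\psi\in\Pi_{m+1}$. So both languages are in $\Pi_{m+3}$.

\subsection{The bounded case}

Assume that $M$ is bounded, and choose $B\geq1$ strictly greater than the width of every run. We weaken (B1) and (B2) by looking only at sequences of at most $B$ nodes.

For $w\in\Gamma^+$ define a formula $\pat_w$ by
\[
\pat_a=\Diamond(a\wedge\mathit{marked}),\qquad
\pat_{aw}=\Diamond\bigl(a\wedge\Diamond(b\wedge\pat_w)\bigr).
\]
It says that one can descend, through $\Gamma$-nodes and bags in turn, so as to read $w$ and end at a marked node. By \eqref{eq-closure} it is in $\Sigma_m$. Let
\[
\good^B_a=\bigwedge_{1\leq|w|\leq B}\Bigl(\pat_w\rightarrow\bigvee_{w'}\pat_{w'}\Bigr),
\]
where $w'$ ranges over the nonempty prefixes of $w$ whose last letter $a'$ satisfies $(a,a')\in V$.

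The formula $\good_a$ implies $\good^B_a$: cut a descent that reads $w$ at its first marked $\Gamma$-node. But $\good^B_a$ does not require $w'$ to be read on the same branch as $w$, and it is in $\BS_m$.

Let $S$ be defined by the following conditions.
\begin{itemize}
\item[(S1)] Every active $\Gamma$-node with label $a\notin E$ has a bag that satisfies $\good^B_a$.
\item[(S2)] There is no sequence $x_1,\dots,x_j$ of intact $\Gamma$-nodes, with $1\leq j\leq B$, such that $x_1$ is the root, each $x_{i+1}$ is a member of a bag of $x_i$, and the label of $x_j$ is outside $I$.
\end{itemize}
Condition (S1) is a universal quantifier followed by a $\Sigma_{m+1}$ formula, and (S2) is in $\Pi_{m+1}$. So $S\in\Pi_{m+2}$. Moreover (B1) implies (S1) and (B2) implies (S2), so $L'\subseteq S$. The next lemma completes the proof of Proposition~\ref{prop-main}(1).

\begin{lem}\label{lem-bounded}
$L\cap S=\emptyset$.
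\end{lem}

\begin{proof}
Suppose that $t\in L\cap S$. We construct active $\Gamma$-nodes $x_1,x_2,\dots$ with labels $a_1,a_2,\dots$, starting at the root by (A1). If $a_i\notin E$, then (S1) gives a bag $y_i$ of $x_i$ that satisfies $\good^B_{a_i}$. By (A3), $y_i$ has an active member $x_{i+1}$ with $(a_i,a_{i+1})\in H$. Since $t$ is finite, we reach a node $x_\ell$ with $a_\ell\in E$. It is marked by (A2).

We define $\pi(i)$ for $i=\ell-1,\dots,1$ so that
\begin{itemize}
\item $a_i\cdots a_\ell$ with the pointers $\pi(i),\dots,\pi(\ell-1)$ is a run, up to a shift of the indices, and
\item $y_i$ satisfies $\pat_{a_{i+1}\cdots a_{\pi(i)}}$.
\end{itemize}
Let $p=\ell$ if $i=\ell-1$, and $p=\pi(i+1)$ otherwise. Let $w=a_{i+1}\cdots a_p$. Then $y_i$ satisfies $\pat_w$. In the first case this is because $x_\ell$ is marked, and in the second it follows from the property of $y_{i+1}$. We also have $|w|\leq B$. In the first case $|w|=1$, and in the second the run that starts at $i+1$ has width less than $B$.

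Since $y_i$ satisfies $\good^B_{a_i}$, there is $q$ with $i<q\leq p$ such that $(a_i,a_q)\in V$ and $y_i$ satisfies $\pat_{a_{i+1}\cdots a_q}$. Set $\pi(i)=q$. Both properties now hold for $i$.

Thus $a_1\cdots a_\ell$ is a run. If $\ell=1$, then $a_1\notin I$. Otherwise $a_{\pi(1)}\notin I$ and $\pi(1)\leq B$. All the $x_i$ are intact by (A2), so either case contradicts (S2).
\end{proof}

\subsection{The unbounded case}

Assume that $M$ is not bounded. Fix $k$ and write $\pre_j$ for $\pre_{j,k}$. Choose $N$ large enough for Lemma~\ref{lem-hide} at all levels up to $m+2$. By Lemma~\ref{lem-pointer} there is a run $a_1\cdots a_\ell$, with pointer map $\pi$, whose first $N$ letters are in $I$. In particular $\ell>N$. We use Lemma~\ref{lem-basic}(1) and (2) freely.

\paragraph{\bf Flags.}
We define trees $F_j^-\pre_jF_j^+$. The trees $F_0^-$ and $F_0^+$ are single nodes with labels $0$ and $1$ respectively. They are related by $\pre_0$ because they have the same shape. Let $F_{j+1}^-=b[(F_j^+)^N]$. Let $F_{j+1}^+$ be obtained from it by replacing one copy of $F_j^+$ with $F_j^-$, as given by Lemma~\ref{lem-hide}. By induction on $j\geq1$, the formula $\varphi_j$ holds at the root of $F_j^+$ and fails at the root of $F_j^-$.

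For signs $\alpha,\beta$ and a tree $W$ with root label $b$, let
\[
G_i(\alpha,\beta,W)=a_i\bigl[\,f_1[F_m^\alpha],\ f_2[F_m^\beta],\ f_3[F_{m+1}^+],\ W^N\,\bigr].
\]
Define $G_\ell(\alpha,\beta)$ in the same way, without the copies of $W$. The root of such a tree is intact. It is marked if and only if $\alpha=+$, and idle if and only if $\beta=+$.

\paragraph{\bf Pointers.}
For $1\leq i,j\leq\ell$ we define a tree $R_i^j$. It is an idle copy of the run from position $i$ on, marked from position $j$ on:
\[
R_\ell^j=G_\ell(+,+),\qquad
R_i^j=G_i\bigl(\alpha,+,b[(R_{i+1}^j)^N]\bigr)\quad(i<\ell),
\]
where $\alpha=+$ if and only if $i\geq j$. Decreasing $j$ only replaces copies of $F_m^-$ with $F_m^+$. Hence
\begin{equation}\label{eq-mono}
j\leq j'\quad\Longrightarrow\quad R_i^{j'}\pre_mR_i^j.
\end{equation}
For $i<\ell$ let
\[
U_i=b\bigl[(R_{i+1}^{\pi(i)})^N\bigr].
\]
The topmost marked $\Gamma$-nodes of $U_i$ have label $a_{\pi(i)}$. So the root of $U_i$ satisfies $\good_{a_i}$.

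\paragraph{\bf Nested hiding.}
By downward induction on $i$ we construct trees $T_i$ and $T'_i$ such that
\begin{align}
T_i&\pre_mR_i^{\pi(i-1)}&&\text{if }i\geq2,\label{eq-one}\\
T_i&\pre_{m+2}T'_i.\label{eq-two}
\end{align}
Let $T_\ell=T'_\ell=G_\ell(+,-)$. Both properties are clear for $i=\ell$.

Let $i<\ell$. By \eqref{eq-one} for $i+1$ and Lemma~\ref{lem-hide}, we can replace one of the $N$ copies of $R_{i+1}^{\pi(i)}$ in $U_i$ with $T_{i+1}$ so that the resulting tree $W_i$ satisfies
\[
U_i\pre_{m+1}W_i\qquad\text{and}\qquad W_i\pre_mU_i.
\]
Let $T_i=G_i(-,-,W_i)$. Since $\pi(i)>i$, we have
\[
T_i\pre_mG_i(-,+,U_i)=R_i^{\pi(i)}.
\]
If $i\geq2$, then $\pi(i-1)\leq\pi(i)$, and \eqref{eq-mono} gives \eqref{eq-one}.

Let $W'_i$ be $W_i$ with this copy of $T_{i+1}$ replaced by $T'_{i+1}$. By \eqref{eq-two} for $i+1$ we have $W_i\pre_{m+2}W'_i$. Therefore
\[
T_i\pre_{m+2}G_i(-,-,W'_i)\qquad\text{and}\qquad U_i\pre_{m+1}W'_i.
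\]
By Lemma~\ref{lem-hide}, we can replace one of the $N$ copies of $W'_i$ in $G_i(-,-,W'_i)$ with $U_i$ so that the resulting tree $T'_i$ satisfies $G_i(-,-,W'_i)\pre_{m+2}T'_i$. This gives \eqref{eq-two}.

\paragraph{\bf The trees $T$ and $T'$.}
In both $T_1$ and $T'_1$, a $\Gamma$-node with exactly $i-1$ $\Gamma$-nodes strictly above it has label $a_i$.

Let $T=T_1$. It satisfies (A1) and (A2) by construction. Its active $\Gamma$-nodes are the roots of the copies of the $T_i$. For $i<\ell$, every bag of such a node is the root of a copy of $W_i$, and has the root of $T_{i+1}$ as a member. So (A3) holds and $T\in L$. All $\Gamma$-nodes of $T$ are intact and $a_\ell\notin I$, so (B2) fails and $T\notin L'$.

The active $\Gamma$-nodes of $T'_1$ are the roots of the copies of the $T'_i$. For $i<\ell$, such a node has the root of $U_i$ as a bag. So $T'_1$ satisfies (B1).

It remains to obtain (B2). Suppose that some $\Gamma$-node violates it. Its label is outside $I$, so it has at least $N$ $\Gamma$-nodes strictly above it, all of them intact. The copies of $F_{m+1}^+$ below their $f_3$-members are pairwise disjoint subtrees. By Lemma~\ref{lem-hide}, we can replace one of them with $F_{m+1}^-$ and move up in $\pre_{m+2}$. One $\Gamma$-node ceases to be intact and no other flag changes, so (B1) is preserved.

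After finitely many such steps we obtain a tree $T'\in L'$ with
\[
T\pre_{m+2}T'_1\pre_{m+2}T'.
\]
All these trees are binary. This proves item~(2) and completes the proof of Proposition~\ref{prop-main}.\qed

\section{Unranked trees with the child relation}\label{sec-child}

The hypothesis $m\geq2$ served a single purpose. It made $\Sigma_m$ closed under $\Diamond$, which placed $\mathit{marked}$, $\mathit{idle}$ and $\pat_w$ in $\Sigma_m$. With the child relation and unbounded arity, it can be dropped.

\begin{proof}[Proof of Theorem~\ref{thm-child}]
Read Section~\ref{sec-undec} with three changes. The members of a node are its children. The tree $a[t_1,\dots,t_r]$ has the roots of $t_1,\dots,t_r$ as the children of its root. The classes $\Sigma_j$ and $\Pi_j$ refer to the signature made of $\leq$ and the child relation.

Being a member is now an atomic formula, so $\Sigma_j$ formulas are closed under $\Diamond$ for every $j\geq1$. Hence $\mathit{marked}$, $\mathit{idle}$ and $\pat_w$ are in $\Sigma_m$ for every $m\geq1$. The $\Pi_1$ test for the root occurs only in sentences for which we claimed level $m+1\geq2$ or higher, so those bounds are unchanged.

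Lemma~\ref{lem-bounded} and the construction of $T$ and $T'$ are unaffected, since Section~\ref{sec-necessary} applies to all trees. Thus Proposition~\ref{prop-main} holds for all $m\geq1$, with $T$ and $T'$ unranked. Statements (a)--(d) in the proof of Theorem~\ref{thm-main} are then equivalent to the boundedness of $M$ for every $n\geq3$.
\end{proof}

\section{Deciding $\Sigma_2$}\label{sec-two}

In this section $\sigma$ is $\{\leq\}$ or $\{\leq,\lex\}$, and $L,L'$ are defined in MSO over $\sigma$. Since being binary is definable from $\leq$, it is enough to treat unranked trees.

If a set $Y$ of nodes of $t$ has a least element for $\leq$, the substructure induced by $Y$ is a tree, which we denote by $t|_Y$. A set $X$ of nodes of $t$ is a \emph{certificate} if there is no such $Y\supseteq X$ with $t|_Y\in L'$. Supersets of certificates are certificates. The next proposition is a version for separation of the generalized \L o\'s--Tarski theorem of~\cite{SAC14}.

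\begin{prop}\label{prop-cert}
$L$ is separable from $L'$ in $\Sigma_2(\sigma)$ if and only if there is a number $N$ such that every tree of $L$ has a certificate with at most $N$ nodes.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm-two} using Proposition~\ref{prop-cert}]
Colcombet and L\"oding proved that boundedness is decidable for cost MSO over finite ranked trees~\cite{CL10}. We need the following special case. Given an MSO formula $\psi(X)$, one can decide whether there is $N$ such that every tree has a set $X$ of at most $N$ nodes that satisfies $\psi$. This carries over to unranked trees through the first-child/next-sibling encoding.

Let $\psi(X)$ say that the tree is not in $L$ or that $X$ is a certificate. This is an MSO formula, because $t|_Y\in L'$ is expressed by restricting the quantifiers of the sentence for $L'$ to $Y$. So separation is decidable for $\Sigma_2(\sigma)$. Exchanging the two inputs gives separation for $\Pi_2(\sigma)$, and membership is separation from the complement.
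\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-cert}]
Suppose that $\exists x_1\cdots x_N\,\theta$ is a separator, with $\theta$ universal. Let $t\in L$ and let $X$ consist of witnesses for $x_1,\dots,x_N$. Universal formulas are preserved in induced substructures. So every $t|_Y$ with $Y\supseteq X$ satisfies the separator and lies outside $L'$. Thus $X$ is a certificate.

Conversely, let $N\geq1$ be a bound as in the statement. Consider all pairs $(s,\bar y)$ where $s\in L'$ and $\bar y$ is an $N$-tuple of nodes of $s$. Record in the label of each node which components of $\bar y$ are equal to it. By Kruskal's theorem~\cite{Kru60}, trees over a finite alphabet are well-quasi-ordered by the embeddings that preserve labels and preserve and reflect $\leq$ and $\lex$. So there are finitely many such pairs $(s_1,\bar y_1),\dots,(s_r,\bar y_r)$ such that every such pair contains one of them as an induced substructure.

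Let $\eta_i(\bar x)$ be the existential formula saying that $s_i$ embeds in the tree as an induced substructure, with $\bar y_i$ sent to $\bar x$. The sentence
\[
\exists\bar x\ \bigwedge_{i\leq r}\neg\eta_i(\bar x)
\]
is in $\Sigma_2(\sigma)$, and it fails on $L'$ by the choice of the pairs. Let $t\in L$ and let the $N$-tuple $\bar x$ enumerate a nonempty certificate, with repetitions if needed. If $\eta_i(\bar x)$ held, the image $Y$ of the embedding would contain the certificate and satisfy $t|_Y\in L'$. So the sentence holds on $L$.
\end{proof}

\section{Discussion}

Over trees, the alternation hierarchy with the ancestor relation has a decidable characterization at $\Sigma_2$ and has none from $\Sigma_5$ on.

\paragraph{\bf Complexity.}
For a finite signature, membership and separation are recursively enumerable: list the sentences of the fragment and test each of them. Our reductions start from the halting problem, so for finite signatures the problems in Theorems~\ref{thm-main} and~\ref{thm-child} are complete for this class.

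The algorithm of~\cite{PS11} computes from an automaton a size of neighborhoods that suffices whenever the language is locally testable. No bound of this kind exists at the undecidable levels. A computable bound on the size of a defining $\Sigma_n$ sentence would leave finitely many candidates to test.

\paragraph{\bf First-order inputs.}
The language $K$ of Section~\ref{sec-undec} is the union of a $\Pi_{m+3}$ language and a $\Sigma_{m+3}$ language. So for $n\geq5$ it is undecidable whether a $\BS_n$ sentence is equivalent, over finite trees, to a $\Sigma_n$ sentence. In particular, the least $n$ for which a first-order sentence has a $\Sigma_n$ equivalent cannot be computed, although equivalence of sentences is decidable. Since all our languages are first-order definable, the reduction says nothing about definability in full first-order logic.

\paragraph{\bf Open problem.}
We have not located the exact boundary. With the ancestor relation alone, our results do not cover separation for $\BS_2$, $\Sigma_3$ and $\BS_3$, nor membership for the levels from $\BS_2$ to $\BS_4$. With the child relation, trees are not well-quasi-ordered by embedding, so the argument of Section~\ref{sec-two} does not apply to $\Sigma_2$. An algorithm for separation at that level over unranked trees would show that the bound $n\geq3$ for $\Sigma_n$ in Theorem~\ref{thm-child} is optimal.

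\end{document}
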